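\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Theorem~\ref{thm:main}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notrems}[theorem]{Notation and Remarks}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\U}{{\operatorname{U}}}
\newcommand{\SU}{{\operatorname{SU}}}
\newcommand{\SO}{{\operatorname{SO}}}
\newcommand{\SL}{{\operatorname{SL}}}
\newcommand{\Symp}{{\operatorname{Sp}}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\la}{\langle}
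\newcommand{\ra}{\rangle}
\newcommand{\inv}{^{-1}}
\renewcommand{\theta}{\vartheta}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Central extensions and the Laplace spectrum]
{Central extensions of fundamental groups and the Laplace spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Laplace spectrum of a closed Riemannian manifold
does not determine whether its fundamental group is residually
finite, linear, or virtually abelian. More generally, any finite
collection of central extensions of one finitely presented group by
finitely generated abelian groups is realized by the fundamental
groups of mutually isospectral closed manifolds. The same is true
for noncentral extensions with finite monodromy. We also obtain two
isospectral ten-dimensional manifolds such that one admits a metric
of nonnegative sectional curvature, while the other admits no metric
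of nonnegative Ricci curvature.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

\noindent
Two closed Riemannian manifolds are \emph{isospectral} if their
Laplace operators on functions have the same eigenvalues with the
same multiplicities. A property is \emph{audible} if isospectral
manifolds always agree with respect to it.

The heat trace of a manifold can be written as a sum over the
conjugacy classes of its fundamental group. This suggests asking
which algebraic properties of that group are audible. Its
isomorphism type is not, as M.-F.~Vign\'eras~\cite{Vi} showed by
means of hyperbolic three-manifolds. Further examples come from
T.~Sunada's method~\cite{Su}, and M.~Colantonio and
E.~Lauret~\cite{CL} have recently found examples among spherical
space forms. By work of A.~Lubotzky, B.~Samuels and
U.~Vishne~\cite{LSV}, isospectral locally symmetric spaces need not
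even be commensurable. The constructions of C.~Gordon~\cite{Go93},
\cite{Go94} yield lattices in nonisomorphic two-step nilpotent Lie
groups.

In each of these pairs, however, the two groups are still of the same
kind: They are commensurable, or lattices in one semisimple group, or
both two-step nilpotent and not virtually abelian. To our knowledge,
it has remained open whether basic properties such as residual
finiteness, linearity, or virtual commutativity are audible. Recall
that a group is \emph{residually finite} if its subgroups of finite
index have trivial intersection. For a fundamental group this means
that every noncontractible loop has a nonclosed lift to some finite
cover.

We answer these questions in the negative by proving the following
realization theorem.

\begin{maintheorem}
Let $G_1,\ldots,G_r$ be finitely presented groups. For each~$i$, let
$A_i$ be a finitely generated abelian normal subgroup of~$G_i$ whose
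centralizer has finite index in~$G_i$. If the groups $G_i/A_i$ are
all isomorphic, then there exist mutually isospectral closed
connected Riemannian manifolds $M_1,\ldots,M_r$ with
$\pi_1(M_i)\cong G_i$. If each $A_i$ is central and generated by
$k_i$ elements, then their dimension can be taken to be
$4+8(k_1+\ldots+k_r)$.
\end{maintheorem}

Thus no audible property of fundamental groups can distinguish a
group from its quotient by a central cyclic subgroup. Applied to
P.~Deligne's central extension of $\Symp(4,\Z)$, the theorem gives
two isospectral twelve-dimensional manifolds such that the
fundamental group of one is a group of integer matrices, while that
of the other is not residually finite; see Corollary~\ref{cor:rf}.
Further inaudible properties are listed in Corollary~\ref{cor:list}.

Our manifolds are fiber bundles over a common base. We compare their
spectra separately for each representation of the structure group,
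which is a torus or a finite extension of a torus. This principle is
due to Gordon~\cite{Go94} and was developed by Gordon and
E.~Wilson~\cite{GW} and by D.~Schueth~\cite{Sch}; see
C.~Sutton~\cite{Sut} for the related notion of equivariant
isospectrality. In the usual applications one fixes the fiber and
changes the connection. Here we fix the connection and change the
fiber. The two fibers are isospectral on each weight space of a
circle action, although the orbits generate an infinite cyclic
fundamental group in one of them and are contractible in the other.
The Euler class therefore produces an extension of the fundamental
group of the base in only one of the two total spaces.

The fibers are circle quotients of $\U(3)$ and of
$\SU(2)\times\SO(4)$. The closest earlier result of which we know is
due to J.~An, J.-K.~Yu and J.~Yu~\cite{AYY}. They proved that
$\U(2n+1)$ and $\Symp(n)\times\SO(2n+2)$, suitably embedded in
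$\SU(4n+2)$, have the same dimension datum, so that the two simply
connected quotients of $\SU(4n+2)$ are isospectral; see also~\cite{Yu}.
We use the same pair of groups, with $n=1$, but need an identity
between the heat kernels of the groups themselves. We prove it
directly, using the classical device of splitting a determinant into
an even and an odd part.

Section~\ref{sec:isosp} contains the construction of the fibers and
the proof of isospectrality. In Section~\ref{sec:pi} we construct
base manifolds and principal bundles which lead to prescribed
fundamental groups, and we deduce the main theorem.
Section~\ref{sec:explic} applies it to specific groups. In
Section~\ref{sec:struct} we identify the manifolds arising over a
two-dimensional torus, derive the statement on nonnegative curvature,
and point out what the method leaves undecided.

\section{Isospectral fiber bundles}
\label{sec:isosp}

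\noindent
All functions are complex valued. For a closed Riemannian
manifold~$F$ we denote by $V_\lambda(F)$ the $\lambda$-eigenspace of
the nonnegative Laplace operator~$\Delta_F$. Let $K$ be a compact Lie
group, not necessarily connected.

\begin{definition}
\label{def:bundle}\
\begin{itemize}
\item[(i)]
Two closed Riemannian manifolds $F,F'$ with isometric $K$-actions
are \emph{$K$-isospectral} if the unitary representations
$V_\lambda(F)$ and $V_\lambda(F')$ of~$K$ are equivalent for
every~$\lambda$.
\item[(ii)]
Let $P$ be a principal $K$-bundle with connection over a closed
Riemannian manifold~$B$, and let $F$ be as in~(i). The
\emph{connection metric} on $P\times_KF$ is the metric which agrees
with that of~$F$ on the fibers, is the pullback of that of~$B$ on the
horizontal spaces, and makes the horizontal spaces orthogonal to the
fibers.
\end{itemize}
\end{definition}

The next statement follows from the standard decomposition of the
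Laplacian into a horizontal and a vertical part~\cite{BB}. We include
the short argument.

\begin{proposition}
\label{prop:bundle}
If $F$ and $F'$ are $K$-isospectral, then $P\times_KF$ and
$P\times_KF'$, endowed with their connection metrics, are
isospectral.
\end{proposition}

\begin{proof}
Let $M:=P\times_KF$. Regard smooth functions on~$M$ as
$K$-equivariant maps from $P$ to $C^\infty(F)$, and write $\nabla$
for the covariant derivative defined by the connection. The
Riemannian measure of~$M$ is locally the product of the measures of
$B$ and~$F$. Splitting differentials into horizontal and vertical
parts, we get
$$
\int_M\la df_1,df_2\ra=
\int_B\bigl(\la\nabla f_1,\nabla f_2\ra_{T^*B\otimes L^2(F)}
+\la\Delta_Ff_1,f_2\ra_{L^2(F)}\bigr)
$$
for all $f_1,f_2\in C^\infty(M)$. The maps with values in
$V_\lambda(F)$ are the sections of the hermitian vector bundle
$P\times_KV_\lambda(F)$, and the formula shows that $\Delta_M$ acts
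on them as $\nabla^*\nabla+\lambda$. These spaces of sections are
mutually orthogonal, and their sum is dense in $L^2(M)$. Hence the
spectrum of~$M$ is the union, with multiplicities, of the spectra of
the operators $\nabla^*\nabla+\lambda$. A unitary equivalence from
$V_\lambda(F)$ to $V_\lambda(F')$ induces a parallel unitary
isomorphism between the associated vector bundles, and this
isomorphism intertwines the corresponding operators.
\end{proof}

\begin{notrems}
\label{not:groups}
Let $S^1\subset\C$ be the unit circle, and let $R(z)\in\SO(2)$ be
multiplication by $z\in S^1$ on $\R^2=\C$.
\begin{itemize}
\item[(i)]
Let $C:=\U(3)$, with the bi-invariant metric given by $-\tr(XY)$.
Let $C':=\SU(2)\times\SO(4)$, with the product of the bi-invariant
metrics given by $-\frac12\tr(XY)$ on both factors.
\item[(ii)]
We identify $(t_1,t_2,t_3)\in(S^1)^3$ with the elements
$$
\diag(t_1,t_2,t_3),\qquad
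\bigl(\diag(t_1,t_1\inv),\,\diag(R(t_2),R(t_3))\bigr)
$$
of the standard maximal tori of $C$ and~$C'$, respectively. In both
cases the characters of the torus are the maps
$t\mapsto t^x:=t_1^{x_1}t_2^{x_2}t_3^{x_3}$ with $x\in\Z^3$, and the
metric induces the standard euclidean norm on~$\Z^3$.
\item[(iii)]
The Weyl group of~$C$ consists of the permutations of the three
coordinates. The Weyl group of~$C'$ is generated by the three
commuting reflections which send $t$ to
$$
(t_1\inv,t_2,t_3),\qquad(t_1,t_3,t_2),\qquad(t_1,t_3\inv,t_2\inv).
$$
Half the sum of the positive roots is $\rho=(1,0,-1)$ for~$C$ and
$\rho=(1,1,0)$ for~$C'$. In both cases $\rho\in\Z^3$ and
$|\rho|^2=2$.
\item[(iv)]
For either group, with Weyl group~$W$, put
$$
D_x(t):=\sum_{w\in W}\sgn(w)\,t^{wx}.
$$
The irreducible representations correspond to the strictly dominant
$x\in\Z^3$, the highest weight being $x-\rho$. By Weyl's formula, the
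character is $\chi_x=D_x/D_\rho$ on the torus. The Laplace operator
acts on the matrix coefficients of this representation as the scalar
$|x|^2-|\rho|^2=|x|^2-2$.
\item[(v)]
For $v,z\in S^1$ define
$$
h(v,z):=(v,z,v\inv)\in C,\qquad h'(v,z):=(v,v,z)\in C'.
$$
\end{itemize}
\end{notrems}

\begin{lemma}
\label{lem:trace}
Let $(u,v,z)\in(S^1)^3$ act on~$C$ by $c\mapsto h(u,1)\,c\,h(v,z)$,
and on~$C'$ by $c\mapsto h'(u,1)\,c\,h'(v,z)$. Then $C$ and $C'$ are
$(S^1)^3$-isospectral.
\end{lemma}

\begin{proof}
Fix $0<q<1$, and consider either of the two groups. For elements
$s,t$ of the maximal torus, let $\Theta(s,t)$ be the trace of the
composition of $q^\Delta$ with pullback by $c\mapsto sct$. The
Peter--Weyl theorem gives
$$
\Theta(s,t)=\sum_{x\text{ strictly dominant}}
\chi_x(s)\chi_x(t)\,q^{|x|^2-2}.
$$
This series is dominated by the heat trace, so $\Theta$ is
continuous. We have $D_{wx}=\sgn(w)D_x$, and $D_x=0$ if $x$ is fixed
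by a reflection in~$W$. Consequently,
\begin{equation}
\label{eq:weyl}
\begin{split}
q^2D_\rho(s)D_\rho(t)\,\Theta(s,t)
&=\sum_{x\in\Z^3}s^xD_x(t)\,q^{|x|^2}\\
&=\sum_{w\in W}\sgn(w)\prod_{i=1}^3\theta\bigl(s_i\,(wt)_i\bigr),
\end{split}
\end{equation}
where $\theta(y):=\sum_{n\in\Z}y^nq^{n^2}$. Observe that
$\theta(y\inv)=\theta(y)$.

For~$C$, with $s=h(u,1)$ and $t=h(v,z)$, the right hand side
of~(\ref{eq:weyl}) is
$$
\det\begin{pmatrix}
\theta(uv)&\theta(uz)&\theta(u/v)\\
\theta(v)&\theta(z)&\theta(v)\\
\theta(u/v)&\theta(u/z)&\theta(uv)
\end{pmatrix}.
$$
Subtract the third column from the first, and then add the first row
to the third. The last two entries of the first column become zero,
and we obtain
\begin{equation}
\label{eq:factor}
\begin{split}
&\bigl(\theta(uv)-\theta(u/v)\bigr)\\
&\quad\cdot\bigl(\theta(uv)\theta(z)+\theta(u/v)\theta(z)
-\theta(uz)\theta(v)-\theta(u/z)\theta(v)\bigr).
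\end{split}
\end{equation}

For~$C'$, with $s=(u,u,1)$ and $t=(v,v,z)$, the right hand side
of~(\ref{eq:weyl}) is the product of the sums belonging to $\SU(2)$
and $\SO(4)$. The former is the first factor in~(\ref{eq:factor}).
The Weyl group of $\SO(4)$ sends $(v,z)$ to $(v,z)$ and
$(v\inv,z\inv)$ with sign~$+1$, and to $(z,v)$ and $(z\inv,v\inv)$
with sign~$-1$. Thus the latter sum is the second factor
in~(\ref{eq:factor}).

The Weyl denominators agree as well. For~$C$ we have
\begin{align*}
D_\rho(h(v,z))&=v^2-v^{-2}-vz-vz\inv+v\inv z+v\inv z\inv\\
&=(v-v\inv)(v+v\inv-z-z\inv),
\end{align*}
and the last expression is $D_\rho(h'(v,z))$ for~$C'$. This includes
the case $z=1$. The common value of $D_\rho(s)D_\rho(t)$ is nonzero
for a dense set of triples $(u,v,z)$. By continuity, the two
traces~$\Theta$ therefore agree for all $(u,v,z)$ and all~$q$.
Comparing the coefficients of~$q^\lambda$, we find that
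$V_\lambda(C)$ and $V_\lambda(C')$ have the same character.
\end{proof}

We can now introduce the two fibers on which all our examples are
based.

\begin{example}
\label{ex:fibers}
Let $S:=\{h(u,1)\mid u\in S^1\}$ and $S':=\{h'(u,1)\mid u\in S^1\}$.
Endow the eight-dimensional manifolds
$$
E:=S\backslash\U(3),\qquad E':=S'\backslash(\SU(2)\times\SO(4))
$$
with the Riemannian submersion metrics. Let $z\in S^1$ act on them by
right multiplication with $h(1,z)$ and $h'(1,z)$, respectively. These
actions are isometric and have the following properties.
\begin{itemize}
\item[(i)]
\emph{$E$ and $E'$ are $S^1$-isospectral.} The cosets of $S$ and~$S'$
are geodesics, since the metrics on the groups are bi-invariant.
Pullback under a Riemannian submersion with totally geodesic fibers
commutes with the Laplace operators. Hence $V_\lambda(E)$ is the
space of $S$-invariant elements of $V_\lambda(C)$, and likewise
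for~$E'$. The claim follows from Lemma~\ref{lem:trace} by passing to
the vectors fixed by the first circle and restricting the action to
the third circle.
\item[(ii)]
\emph{$E$ is equivariantly diffeomorphic to $S^1\times N$, where
$N:=S\backslash\SU(3)$ is simply connected and $S^1$ acts by
multiplication on the first factor.} Indeed, $S$ is a connected
subgroup of the simply connected group $\SU(3)$. Since
$\det h(1,z)=z$, the map $(z,Sc)\mapsto Sc\,h(1,z)$ is a
diffeomorphism of the required kind. Its inverse has first
component $\det:E\to S^1$.
\item[(iii)]
\emph{$E'$ is simply connected.} The loop $u\mapsto\diag(R(u),R(1))$
generates $\pi_1(\SO(4))\cong\Z/2$, so $\pi_1(S')\to\pi_1(C')$ is
onto. Now use the homotopy sequence of $S'\to C'\to E'$.
\end{itemize}
\end{example}

\begin{notation}
\label{not:omega}
Let $\Omega$ be a finite set and $H$ a group of permutations
of~$\Omega$. For a subset $I\subseteq\Omega$ write $T^I:=(S^1)^I$,
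and put $K:=T^\Omega\rtimes H$. For an $H$-invariant subset
$J\subseteq\Omega$, let $F_J$ be the Riemannian product
$$
F_J:=\prod_{\omega\in\Omega}E_\omega\,,\qquad\text{where }
E_\omega:=\begin{cases}E'&\text{if }\omega\in J,\\
E&\text{if }\omega\notin J.\end{cases}
$$
The formula $((t,\sigma)y)_\omega:=t_\omega\cdot y_{\sigma\inv\omega}$
defines an isometric action of~$K$ on~$F_J$. It also defines an
action on~$T^I$ for every $H$-invariant~$I$.
\end{notation}

\begin{corollary}
\label{cor:isosp}
In the situation of~$\mathrm{\ref{not:omega}}$, let $P$ be a
principal $K$-bundle with connection over a closed Riemannian
manifold. Then the manifolds $M_J:=P\times_KF_J$, where $J$ runs
through the $H$-invariant subsets of~$\Omega$, are mutually
isospectral.
\end{corollary}

\begin{proof}
By~\ref{ex:fibers}(i) there is an $S^1$-equivariant unitary map
$U:L^2(E)\to L^2(E')$ which sends each $V_\lambda(E)$ onto
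$V_\lambda(E')$. Put $U_\omega:=U$ for $\omega\in J$, and let
$U_\omega$ be the identity otherwise. Then
$\bigotimes_\omega U_\omega$ sends $V_\lambda(F_\emptyset)$ onto
$V_\lambda(F_J)$ and commutes with~$T^\Omega$. It commutes with~$H$
because $\omega\mapsto U_\omega$ is constant on the $H$-orbits. So
$F_\emptyset$ and $F_J$ are $K$-isospectral, and
Proposition~\ref{prop:bundle} applies.
\end{proof}

\section{Fundamental groups of the bundles}
\label{sec:pi}

\noindent
The fundamental groups of the manifolds~$M_J$ can all be read off
from a single torus bundle.

\begin{lemma}
\label{lem:pi}
In the situation of Corollary~$\mathrm{\ref{cor:isosp}}$, assume that
the base is connected. Let $X:=P\times_KT^\Omega$, and let
$\iota:\Z^\Omega=\pi_1(T^\Omega)\to\pi_1(X)$ be induced by the
inclusion of a fiber. Then $M_J$ is connected, and
$$
\pi_1(M_J)\cong\pi_1(X)/\iota(\Z^J).
$$
\end{lemma}

\begin{proof}
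Let $I:=\Omega\setminus J$ and $X_I:=P\times_KT^I$. The map
$F_J\to T^I$ given by $y\mapsto(\det y_\omega)_{\omega\in I}$ is a
$K$-equivariant submersion. It induces a fiber bundle $M_J\to X_I$
with fiber $N^I\times(E')^J$. This fiber is connected and simply
connected by~\ref{ex:fibers}(ii) and~(iii). Thus $M_J$ is connected
and $\pi_1(M_J)\cong\pi_1(X_I)$. The projection $T^\Omega\to T^I$
induces a fiber bundle $X\to X_I$ with fiber~$T^J$, whose homotopy
sequence gives $\pi_1(X_I)\cong\pi_1(X)/\iota(\Z^J)$.
\end{proof}

To prescribe $\pi_1(X)$ and~$\iota$, we carry out the classical
surgery construction of four-manifolds with given fundamental group
while keeping track of a principal bundle.

\begin{proposition}
\label{prop:surgery}
Let $G$ be a finitely presented group acting on a finite
set~$\Omega$, let $H$ be its image in the symmetric group
of~$\Omega$, and let $K=T^\Omega\rtimes H$. Suppose that
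$p:\Z^\Omega\to G$ is a homomorphism such that
\begin{itemize}
\item[(a)]
$p(g\cdot\ell)=g\,p(\ell)\,g\inv$ for all $g\in G$ and
$\ell\in\Z^\Omega$, and
\item[(b)]
$p(\Z^\Omega)$ acts trivially on~$\Omega$.
\end{itemize}
Then there exist a principal $K$-bundle $P$ over a closed connected
four-manifold and an isomorphism $\pi_1(P\times_KT^\Omega)\cong G$
under which $\iota$ corresponds to~$p$.
\end{proposition}

\begin{proof}
Write $T:=T^\Omega$ and $L:=\Z^\Omega$. Choose an epimorphism
$\phi:\Phi\to G$ from a free group of finite rank~$n$. Let $B_0$ be
the oriented connected sum of $n$ copies of $S^1\times S^3$, so that
$\pi_1(B_0)=\Phi$. Let $P_0$ be the flat principal $K$-bundle
over~$B_0$ with holonomy $\Phi\to G\to H\subseteq K$. Then
$$
X_0:=P_0\times_KT=(L\rtimes\Phi)\backslash(\tilde B_0\times\R^\Omega),
$$
where $\tilde B_0$ is the universal cover. Hence
$\pi_1(X_0)=L\rtimes\Phi$, and the inclusion of a fiber induces the
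inclusion of~$L$.

By~(a), the map
$$
\psi:L\rtimes\Phi\to G,\qquad\psi(\ell,w):=p(\ell)\phi(w),
$$
is an epimorphism. Its domain is finitely generated and its target is
finitely presented. Therefore its kernel is the normal closure of
finitely many elements $(\ell_j,w_j)$. Represent their conjugacy
classes by smooth loops $\gamma_j$ in~$X_0$. By general position and
homotopy lifting, we may assume that the projections~$c_j$ of these
loops to~$B_0$ are disjoint embedded circles. Since $B_0$ is
orientable, the $c_j$ have disjoint closed tubular neighborhoods
$N_j\cong S^1\times D^3$.

We have $\phi(w_j)=p(\ell_j)\inv$, so~(b) shows that the holonomy
of~$P_0$ along~$c_j$ is trivial. Thus $P_0$ is trivial over~$N_j$. In
a trivialization, $\gamma_j$ is the graph of a smooth map
$\tau_j:S^1\to T$. Extend $\tau_j$ to~$N_j$ so that it is independent
of the $D^3$-coordinate. Since $T\subseteq K$ acts on~$T$ by
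translations, we can modify the trivialization of~$P_0$
by~$\tau_j\inv$. After this change, the part of~$X_0$ over~$N_j$ is
identified with $S^1\times D^3\times T$ in such a way that
$$
\gamma_j=S^1\times\{0\}\times\{1\}.
$$

Now form $B$ by removing the interior of each~$N_j$ from~$B_0$ and
attaching $D^2\times S^2$ along $\partial N_j=S^1\times S^2$. Use the
modified trivializations to extend the remaining part of~$P_0$ by the
product bundle over each $D^2\times S^2$. Call the resulting
bundle~$P$, and let $X:=P\times_KT$.

The manifold $X$ arises from~$X_0$ by replacing each
$S^1\times D^3\times T$ with $D^2\times S^2\times T$. The sets
removed are tubular neighborhoods of submanifolds of codimension
three, so their removal does not change the fundamental group. The
homomorphism
$$
\Z\times L=\pi_1(S^1\times S^2\times T)\longrightarrow
\pi_1(D^2\times S^2\times T)=L
$$
is onto. Its kernel is generated by the loop
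$S^1\times\{*\}\times\{1\}$, which is freely homotopic to~$\gamma_j$
in~$X_0$. By van Kampen's theorem, $\pi_1(X)$ is the quotient of
$L\rtimes\Phi$ by the normal closure of the $(\ell_j,w_j)$. Hence
$\psi$ induces an isomorphism $\pi_1(X)\to G$. Using a fiber outside
the~$N_j$, we see that $\iota$ corresponds to $\psi|_L=p$.
\end{proof}

Combining the preceding results gives the theorem announced in the
Introduction.

\begin{theorem}
\label{thm:main}
Let $G_1,\ldots,G_r$ be finitely presented groups. For each~$i$, let
$A_i$ be a finitely generated abelian normal subgroup of~$G_i$ whose
centralizer has finite index in~$G_i$. If the groups $G_i/A_i$ are
all isomorphic, then there exist mutually isospectral closed
connected Riemannian manifolds $M_1,\ldots,M_r$ with
$\pi_1(M_i)\cong G_i$. If each $A_i$ is central and generated by
$k_i$ elements, then their dimension can be taken to be
$4+8(k_1+\ldots+k_r)$.
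\end{theorem}

\begin{proof}
Identify all the groups $G_i/A_i$ with one group~$Q$. It is finitely
presented because $A_1$ is finitely generated. Let $G$ be the
subgroup of $G_1\times\ldots\times G_r$ consisting of the tuples
whose entries have the same image in~$Q$. Then $G$ is an extension
of~$Q$ by the finitely generated abelian group
$A:=A_1\times\ldots\times A_r$, so $G$ is finitely presented. The
projection $G\to G_i$ is onto, with kernel $\prod_{j\ne i}A_j$.

Every element of~$A_i$ has only finitely many conjugates in~$G_i$.
Hence $A_i$ has a finite generating set~$\Omega_i$ which is invariant
under conjugation by~$G_i$. Let $\Omega$ be the disjoint union of
the~$\Omega_i$, with $G$ acting by conjugation. Let
$p:\Z^\Omega\to A\subseteq G$ send the basis vector indexed by
$\omega\in\Omega_i$ to the element~$\omega$ of~$A_i$. Condition~(a)
of Proposition~\ref{prop:surgery} holds by construction, and~(b)
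holds because $A$ is abelian.

Let $P\to B$ be the bundle provided by that proposition. Choose any
Riemannian metric on~$B$ and any connection on~$P$, and put
$M_i:=M_{J_i}$ with $J_i:=\Omega\setminus\Omega_i$. These manifolds
are mutually isospectral by Corollary~\ref{cor:isosp}. By
Lemma~\ref{lem:pi} they are connected, and
$$
\pi_1(M_i)\cong G/p(\Z^{J_i})=G\Big/\prod_{j\ne i}A_j\cong G_i\,.
$$
Their dimension is $4+8|\Omega|$. In the central case any generating
set of~$A_i$ can serve as~$\Omega_i$, which proves the last
statement.
\end{proof}

\section{Explicit pairs of groups}
\label{sec:explic}

\noindent
We now take $r=2$ and let $A_2$ be trivial. In particular,
Theorem~\ref{thm:main} shows that for every central element~$z$ of a
finitely presented group~$G$, the groups $G$ and $G/\la z\ra$ are the
fundamental groups of two isospectral closed twelve-manifolds.

\begin{theorem}[Deligne \cite{De}]
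\label{thm:deligne}
For $n\ge2$, the inverse image of $\Symp(2n,\Z)$ in the universal
covering group of $\Symp(2n,\R)$ is not residually finite.
\end{theorem}

\begin{corollary}
\label{cor:rf}
There are isospectral closed twelve-manifolds $M,M'$ such that
$\pi_1(M')\cong\Symp(4,\Z)$, while $\pi_1(M)$ is neither residually
finite nor linear over any field. Hence residual finiteness and
linearity of the fundamental group are inaudible.
\end{corollary}

\begin{proof}
Let $G$ be the group from Theorem~\ref{thm:deligne} with $n=2$. Since
$\pi_1(\Symp(4,\R))\cong\Z$, it is a central extension of
$\Symp(4,\Z)$ by~$\Z$. The arithmetic group $\Symp(4,\Z)$ is finitely
presented, and therefore so is~$G$. Theorem~\ref{thm:main} yields $M$
and~$M'$ with $\pi_1(M)\cong G$. By Malcev's theorem~\cite{Ma}, every
finitely generated linear group is residually finite. Thus
$\pi_1(M')$ is residually finite, and $G$ is not linear.
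\end{proof}

\begin{corollary}
\label{cor:list}
The spectrum of a closed twelve-manifold determines none of the
following:
\begin{itemize}
\item[(i)] whether its fundamental group is virtually abelian;
\item[(ii)] the nilpotency class of its fundamental group, even if
this group is known to be torsion-free nilpotent;
\item[(iii)] whether its fundamental group is word hyperbolic, or has
infinitely many ends;
\item[(iv)] whether its fundamental group has Kazhdan's
property~$\mathrm{(T)}$.
\end{itemize}
\end{corollary}

\begin{proof}
For $c\ge2$, the group of unipotent upper triangular integer matrices
of size $c+1$ is finitely presented, torsion-free, and nilpotent of
class~$c$. Its center is infinite cyclic, and the quotient by the
center is torsion-free of class $c-1$. This proves~(ii). For $c=2$ the
two groups are the integer Heisenberg group and~$\Z^2$, which
proves~(i).

For~(iii), compare a free group~$\Phi$ of rank two with
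$\Phi\times\Z$. The latter group has one end and contains~$\Z^2$.
For~(iv), compare $\SL(3,\Z)$, which has property~(T), with
$\SL(3,\Z)\times\Z$, which maps onto~$\Z$.
\end{proof}

\begin{remark}
The noncentral case of Theorem~\ref{thm:main} applies, for instance,
to the translation lattice of a crystallographic group. It shows that
any finitely many crystallographic groups with isomorphic point
groups are the fundamental groups of mutually isospectral closed
manifolds. The ranks of the lattices need not agree.
\end{remark}

\section{Structure of the bundles over a two-torus}
\label{sec:struct}

\noindent
If the base is a surface, then no surgery is needed, and the two
total spaces can be described explicitly.

\begin{example}
\label{ex:torus}
Let $P$ be the principal circle bundle with Euler number~$2$ over a
flat torus~$T^2$, endowed with any connection. Thus $P$ is a
Heisenberg manifold with
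$$
\pi_1(P)=\la a,b,c\mid[a,b]=c^2,\ [a,c]=[b,c]=1\ra.
$$
By Proposition~\ref{prop:bundle} and Example~\ref{ex:fibers}(i), the
ten-dimensional manifolds $M:=P\times_{S^1}E$ and
$M':=P\times_{S^1}E'$ are isospectral.
\end{example}

\begin{lemma}
\label{lem:struct}
The manifolds $M$ and $M'$ from Example~$\mathrm{\ref{ex:torus}}$ are
diffeomorphic to $P\times N$ and to $T^2\times E'$, respectively.
\end{lemma}

\begin{proof}
The first statement is immediate from~\ref{ex:fibers}(ii). For the
second, let $g\in\SO(4)$ act on~$E'$ by right multiplication with
$(1,g\inv)$. The circle action on~$E'$ is the composition of this
action with the homomorphism
$$
S^1\ni z\mapsto\diag(R(1),R(z))\inv\in\SO(4).
$$
So $M'$ is associated with the principal $\SO(4)$-bundle obtained
from~$P$ by extending the structure group. The bundle $P$ is trivial
over a disc in~$T^2$ and over its complement, with a clutching map of
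degree~$\pm2$. Since $\pi_1(\SO(4))\cong\Z/2$, this map becomes
nullhomotopic in~$\SO(4)$. Hence the $\SO(4)$-bundle is trivial, and
so is the bundle $M'\to T^2$.
\end{proof}

\begin{corollary}
\label{cor:curv}
There are isospectral closed ten-manifolds $M,M'$ such that $M'$
admits a homogeneous metric of nonnegative sectional curvature, while
$M$ admits no metric of nonnegative Ricci curvature.
\end{corollary}

\begin{proof}
The metric on~$E'$ is homogeneous, and it is nonnegatively curved by
O'Neill's formula. The same then holds for the product metric on
$T^2\times E'$. On the other hand, $\pi_1(M)\cong\pi_1(P)$. Every
subgroup of finite index contains $a^n$ and~$b^n$ for some $n\ge1$,
and $[a^n,b^n]=c^{2n^2}\ne1$. So $\pi_1(M)$ is not virtually abelian.
By the theorem of J.~Cheeger and D.~Gromoll~\cite{CG}, a closed
manifold of nonnegative Ricci curvature has virtually abelian
fundamental group.
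\end{proof}

\begin{remark}
(i) Corollary~\ref{cor:curv} concerns the underlying smooth
manifolds. The nonnegatively curved metric on~$M'$ is not the
connection metric for which $M'$ is isospectral to~$M$.

(ii) Theorem~\ref{thm:main} gives a necessary condition for a
property of fundamental groups to be audible, but it does not
characterize such properties. If $A$ is as in the theorem, then $G$
is amenable if and only if $G/A$ is, and the same holds for virtual
nilpotence. Our construction therefore does not decide whether
amenability or polynomial growth of the fundamental group can be
heard.
\end{remark}

\end{document}
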